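\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Dir}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal distortion of nilpotent Lie groups]{The optimal distortion of
nilpotent Lie groups in spaces with a curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well a nonabelian simply connected nilpotent Lie group can be
mapped into metric spaces of nonpositive or of nonnegative curvature. In both
classes the least distortion of the ball of radius $R$ has order
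$\sqrt{\log R}$, and a nondecreasing function $\rho$ is a lower bound for the
compression of some large scale Lipschitz map exactly when
$\int_1^\infty\rho(t)^2t^{-3}dt<\infty$. We also prove a local version for
arbitrary curvature bounds, and a dichotomy covering all connected Lie groups.
The main tool is a square summable estimate for the collapse of Lipschitz maps
along the commutator subgroup.
\end{abstract}

\maketitle

\section{Introduction}

This paper measures how far a nilpotent Lie group is from embedding
quasi-isometrically into a space whose curvature has a sign. Let $G$ be a
connected Lie group with a left invariant Riemannian distance $d$, and let
$B(R)$ be the closed ball of radius $R$ about the identity. Throughout, $\X$ is
either the class of $CAT_0$ spaces or the class of $CBB_0$ spaces. We call a
nondecreasing function $\rho:[1,\infty)\to[0,\infty)$ \emph{admissible} for
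$(G,\X)$ if there are $X\in\X$, $L<\infty$ and $f:G\to X$ such that
\[
\rho(d(x,y))\le d_X(f(x),f(y))\le L\,(1+d(x,y)),
\]
the first inequality being required for $d(x,y)\ge1$. We write $D_\X(G,R)$ for
the infimum of those $D\ge1$ for which there are $X\in\X$ and $f:B(R)\to X$ with
\[
\frac1D\,d(x,y)-1\le d_X(f(x),f(y))\le d(x,y)+1 .
\]
Our two main results are the following.

\begin{MThm}\label{A}
Let $G$ be a nonabelian simply connected nilpotent Lie group. A nondecreasing
function $\rho$ is admissible for $(G,\X)$ if and only if
\begin{equation}\label{dini}
\int_1^\infty\Big(\frac{\rho(t)}t\Big)^2\frac{dt}t<\infty .
\end{equation}
\end{MThm}

\begin{MThm}\label{B}
Let $G$ be a nonabelian simply connected nilpotent Lie group. There is a
constant $C$, depending only on $(G,d)$, such that for all $R\ge2$
\[
C^{-1}\sqrt{\log R}\le D_\X(G,R)\le C\sqrt{\log R}.
\]
The least biLipschitz distortion of $B(R)$ in members of $\X$ obeys the same
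bounds.
\end{MThm}

A $CAT_\kappa$ (resp.\ $CBB_\kappa$) space is a complete space with curvature
at most (resp.\ at least) $\kappa$ in the sense of triangle comparison, and a
$CBA_\kappa$ space is one which is locally $CAT_\kappa$. We assume neither local
compactness nor finite dimension. The maps that realize Theorems \ref{A} and
\ref{B} take values in Hilbert space and come from constructions of Assouad
\cite{As} and Tessera \cite{Te}. What is new is that no curved target does
better.

Pauls \cite{Pa} proved that $G$ has no quasi-isometric embedding into a $CAT_0$
or a locally compact $CBB_0$ space. Li \cite[Theorems 1.3 and 1.4]{Li} made this
quantitative by coarse differentiation. For nonabelian finitely generated
torsion-free nilpotent groups he obtained a distortion bound $(\log R)^c$, with
an unspecified $c>0$ that may depend on the group and the target. To our
knowledge this was the best general bound for these targets. Sharp bounds were
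known for linear targets. For the Heisenberg group they are due to Austin, Naor
and Tessera \cite{ANT} in Hilbert space, and to Lafforgue and Naor \cite{LN} in
uniformly convex Banach spaces. Ryoo \cite{Ry} extended them to all nilpotent
groups. Those proofs use representation theory or Littlewood--Paley theory,
which need the linear structure of the target.

The statements about admissibility and about $D_\X$ are quasi-isometry
invariant. By the theorems of Gromov and Malcev, they therefore hold for every
finitely generated group of polynomial growth that is not virtually abelian. The
local nonembedding theorem \cite[Theorem C]{Pa} also has a sharp form.

\begin{MThm}\label{C}
Let $U$ be a nonempty open subset of a nonabelian Carnot group with its
Carnot-Carath\'eodory metric $d$, and let $\rho:(0,1]\to[0,\infty)$ be
nondecreasing. Suppose that $f$ is a Lipschitz map of $U$ into a $CBA_\kappa$
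or $CBB_\kappa$ space $X$, and that $d_X(f(x),f(y))\ge\rho(d(x,y))$ whenever
$0<d(x,y)\le1$. Then $\int_0^1\rho(t)^2t^{-3}dt<\infty$. Conversely, if the
integral is finite, there is such a map into Hilbert space.
\end{MThm}

Cornulier \cite{Co} used the theorem of Pauls to decide which connected Lie
groups embed quasi-isometrically into $CAT_0$ spaces. With the help of his
structure theory we can remove the assumption of nilpotency.

\begin{MThm}\label{D}
Let $G$ be any connected Lie group. Exactly one of the following holds.
\begin{enumerate}
\item $G$ embeds quasi-isometrically into a member of $\X$.
\item The admissible functions for $(G,\X)$ are those satisfying \eqref{dini},
and $D_\X(G,R)$ is comparable to $\sqrt{\log R}$ for $R\ge2$.
\end{enumerate}
For the class of $CBB_0$ spaces, (1) holds only when $G$ is quasi-isometric to
$\R^n$ for some $n\ge0$.
\end{MThm}

These results rest on an intermediate theorem, which is a nonlinear counterpart
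of the ``vertical versus horizontal'' inequalities of \cite{LN,Ry}. We write
$|g|=d(e,g)$.

\begin{MThm}\label{E}
Let $G$ be a simply connected nilpotent Lie group with a left invariant
Riemannian or Carnot-Carath\'eodory metric $d$. Let $R\ge1$, and let $X$ be a
$CAT_0$ space or a $CBB_\kappa$ space with $\kappa\ge-R^{-2}$. Suppose
$f:B(3R)\to X$ is Borel, has separable image, and satisfies
$d_X(f(x),f(y))\le1+d(x,y)$. Then
\[
\sum_{1\le2^k\le R}\frac1{4^k}\ \sup_{\substack{w\in[G,G]\\|w|\le2^k}}\
\frac1{\vol B(R)}\int_{B(R)}d_X(f(x),f(xw))^2\,dx\le C,
\]
where $C$ depends only on $(G,d)$.
\end{MThm}

Here is an outline of the proof. As in \cite{ANT}, averaging replaces $f$ by a
left invariant object, namely a function $\psi$ on the group which plays the
role of squared displacement. A telescoping argument, familiar from coarse
differentiation \cite{Li}, shows that horizontal lines are geodesics for $\psi$
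up to an error which is summable over dyadic scales. We then compare parallel
horizontal lines, which is the idea of \cite{Pa}. To keep summability, the
vertical displacement must be bounded \emph{linearly} by this error. We achieve
this by also allowing a small multiple of the unknown quantity at other scales,
which is absorbed after summation. In this approximate sense, parallel
horizontal lines bound flat strips, and this reduces the problem to step two. In
nonnegative curvature the parallelogram law then finishes the proof. In
nonpositive curvature we use barycenters to find, very near the base point, an
approximate axis for a conjugate of a horizontal element.

Sections \ref{nil} and \ref{curv} collect background on nilpotent groups and on
curvature bounds. Section \ref{core} proves the estimate for $\psi$, Theorem
\ref{main}. Section \ref{avg} deduces Theorem \ref{E}, and section \ref{app}
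deduces Theorems \ref{A}--\ref{D}.

\section{Nilpotent Lie groups and Carnot-Carath\'eodory metrics}\label{nil}

A \emph{Carnot group} is a simply connected Lie group $F$ whose Lie algebra is
$V_1\oplus\dots\oplus V_s$, with $[V_j,V_1]=V_{j+1}$ and $V_{s+1}=0$. An inner
product on $V_1$ defines a left invariant Carnot-Carath\'eodory metric. The
automorphism $h_t$ which acts on $V_j$ by $t^j$ satisfies $|h_tg|=t|g|$ for
$t>0$. Put $F_j=\exp(V_j\oplus\dots\oplus V_s)$, so that $F_2=[F,F]$. We write
$g\equiv g'$ when $gF_3=g'F_3$. The group $F_2/F_3$ is central in $F/F_3$, and
$e^xe^y\equiv e^{x+y}e^{[x,y]/2}$.

\begin{Lem}\label{sublinear}
Let $v\in V_1$ and $a^t=e^{tv}$. As $N\to\infty$, uniformly for $(t,w)$ in
bounded subsets of $\R\times F_2$,
\[
|a^{-Nt}(a^tw)^N|=o(N),\qquad|a^{-Nt}wa^{Nt}|=o(N).
\]
\end{Lem}

\begin{proof}
Write $a^tw=\exp(tv+\sum_{j\ge2}z_j)$ with $z_j\in V_j$. The map $h_{1/N}$ sends
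the two elements to $a^{-t}\exp(tv+\sum N^{1-j}z_j)$ and $a^{-t}h_{1/N}(w)a^t$.
Both tend uniformly to $e$.
\end{proof}

Now let $G$ be as in Theorem \ref{E}. Its Haar measure is bi-invariant. By
\cite{Gu}, $\vol B(r)$ is comparable to a power of $r$ for $r\ge1$. Also by
\cite{Gu}, if $\zeta$ lies in the $j$th term of the lower central series of the
Lie algebra but not in the next term, then $|e^{t\zeta}|$ is comparable to
$t^{1/j}$ for $t\ge1$.

\begin{Lem}\label{lift}
There are a Carnot group $F$, a homomorphism $P:F\to G$ and a constant $C$ such
that $|Pg|\le C(1+|g|)$ for all $g$, and every $w\in[G,G]$ equals $P\tilde w$
for some $\tilde w\in F_2$ with $|\tilde w|\le C(1+|w|)$.
\end{Lem}

\begin{proof}
Choose a basis of a complement to the derived algebra of $G$. Let $F$ be the
free nilpotent Lie group on this basis, of the same step as $G$. The natural map
$P$ is onto and open, and it induces an isomorphism of abelianizations. Hence
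$P^{-1}[G,G]=F_2$. In either group, an element $g$ is a product of at most
$1+|g|$ elements of the unit ball. The image of the unit ball of $F$ is bounded,
and the unit ball of $G$ lies in the image of a compact set. Both estimates
follow.
\end{proof}

\section{Curvature bounds for metric spaces}\label{curv}

\subsection{Upper bounds}
Let $X$ be a $CAT_0$ space, and let $[x,y]_\theta$ be the point of the geodesic
from $x$ to $y$ at distance $\theta d(x,y)$ from $x$. We use the following
standard facts, all of which are in \cite{St2}:
\begin{gather}
d(z,[x,y]_\theta)^2\le(1-\theta)d(z,x)^2+\theta d(z,y)^2
-\theta(1-\theta)d(x,y)^2,\label{cat}\\
d([x,y]_\theta,[x',y']_\theta)\le(1-\theta)d(x,x')+\theta d(y,y'),
\label{conv}\\
d(x_1,x_3)^2+d(x_2,x_4)^2\le\sum_{i=1}^4d(x_i,x_{i+1})^2\qquad(x_5=x_1).
\label{quad}
\end{gather}
Points $x_1,\dots,x_n$ have a \emph{barycenter} $q$, the unique minimizer of
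$\sum d(\cdot,x_i)^2$. If $q'$ is the barycenter of $x_1',\dots,x_n'$ and
$z\in X$, then
\begin{equation}\label{bar}
d(q,q')\le\frac1n\sum_id(x_i,x_i'),\qquad
d(z,q)^2\le\frac1n\sum_i\big(d(z,x_i)^2-d(q,x_i)^2\big).
\end{equation}
The measurable maps with separable image from a measure space to $X$, at finite
$L^2$ distance from a given constant map, form a $CAT_0$ space.

\subsection{Lower bounds}

\begin{Lem}\label{LSS}
Let $X$ be a $CBB_\kappa$ space with $\kappa\ge-k^2$. Let $o,x_1,\dots,x_n\in X$
satisfy $d(o,x_i)\le r$, and let $\mu$ be a probability vector. Then
\[
\sum_{i<j}\mu_i\mu_jd(x_i,x_j)^2\le
\Big(\frac{\sinh kr}{kr}\Big)^2\sum_i\mu_id(o,x_i)^2,
\]
where the factor is $1$ if $k=0$.
\end{Lem}

\begin{proof}
Put $d_i=d(o,x_i)$. Choose geodesics from $o$ to the $x_i$, and let
$\alpha_{ij}$ be the angles between them. The inequality of Lang and Schroeder
\cite{LS} (see also \cite{St1}) states that
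$\sum_{i,j}c_ic_j\cos\alpha_{ij}\ge0$ whenever all $c_i\ge0$. The exponential
map of the plane of curvature $-k^2$ is $\frac{\sinh kr}{kr}$-Lipschitz on the
disc of radius $r$. So hinge comparison gives
\[
d(x_i,x_j)^2\le\Big(\frac{\sinh kr}{kr}\Big)^2
\big(d_i^2+d_j^2-2d_id_j\cos\alpha_{ij}\big).
\]
Multiply by $\mu_i\mu_j$, sum, and take $c_i=\mu_id_i$.
\end{proof}

\section{Collapse along the commutator subgroup}\label{core}

Fix a Carnot group $F$ and a basis $v_1,\dots,v_m$ of $V_1$. Let $\Dir$ be the
finite set of the vectors $\pm v_i$ and $\pm v_i\pm v_j$, $i<j$.

\subsection{Definitions and preliminary lemmas}

\begin{Def}
A \emph{gauge} is a function $\psi:F\to[0,\infty)$, bounded on bounded sets,
with $\psi(e)=0$ and $\psi(g^{-1})=\psi(g)$. For $r>0$ put
\begin{align*}
\sigma(r)&=\max_{v\in\Dir}\ \inf_{\lambda\in\R}\ \sup_{|t|\le r}
|\psi(e^{tv})-\lambda t^2|,\\
W(r)&=\sup\big\{|\psi(e^{tv}w)-\psi(e^{tv})|:\ v\in\Dir,\ |t|\le r,\
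w\in F_2,\ |w|\le r\big\}.
\end{align*}
\end{Def}

Taking $t=0$ shows that $\psi(w)\le W(r)$ for $w\in F_2$ with $|w|\le r$. We
treat two cases side by side.

\smallskip
\noindent\emph{Case $(-)$.} The gauge has the form $\psi(g)=d(p,gp)^2$, for an
isometric action of $F$ on a $CAT_0$ space with base point $p$. We write
$\|g\|=d(p,gp)$, and we set $\tau(r)=0$.

\smallskip
\noindent\emph{Case $(+)$.} The gauge is arbitrary, and $\tau(r)$ is the least
nonnegative number such that
\begin{equation}\label{five}
\sum_{i<j}\mu_i\mu_j\psi(g_i^{-1}g_j)\le\sum_i\mu_i\psi(g_i)+\tau(r)
\end{equation}
for all $g_1,\dots,g_4$ with $|g_i|\le r$ and all probability vectors $\mu$.

\smallskip
In both cases, for $|g|,|g'|\le r$ and $0\le\theta\le1$,
\begin{equation}\label{two}
\theta(1-\theta)\psi(gg')\le\theta\psi(g)+(1-\theta)\psi(g')+\tau(r).
\end{equation}
In case $(-)$ this follows from the triangle inequality. In case $(+)$ it is
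\eqref{five} for the points $g^{-1}$ and $g'$. Our goal in this section is the
following estimate.

\begin{Thm}\label{main}
There is a constant $C$, depending only on $F$ and the basis, such that in
either case, if $\psi(g)\le(1+|g|)^2$ for all $g$, then for all $n\ge0$
\[
\sum_{k=0}^n\frac{W(2^k)}{4^k}\le CT,\qquad\text{where }\
T=1+\sum_{k=0}^n\frac{\tau(2^k)}{4^k}.
\]
\end{Thm}

Under this hypothesis $W(r)$, $\sigma(r)$ and $\tau(r)$ are at most $9r^2$ for
$r\ge1$. So adding or removing boundedly many terms with $k\ge0$ changes such
sums by a bounded amount. We begin with the horizontal lines.

\begin{Lem}\label{straight}
Under the hypothesis of Theorem \ref{main},
$\sum_{k=0}^n4^{-k}\sigma(2^k)\le CT$.
\end{Lem}

\begin{proof}
Call a nonnegative sequence \emph{summable} if its sum over $0\le k\le n$ is at
most a constant times $T$. Fix $v\in\Dir$. Put $\ell(t)=\psi(e^{tv})/t$,
$\lambda_k=2^{-k}\ell(2^k)\in[0,4]$ and $\tau_k=4^{-k}\tau(2^{k+2})$. By
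\eqref{two} with $\theta=t'/(t+t')$,
\begin{equation}\label{subadd}
\ell(t+t')\le\ell(t)+\ell(t')+2^{k+2}\tau_k\qquad
(2^{k-1}\le t,t'\le2^{k+2}).
\end{equation}
In particular $\lambda_{k+1}\le\lambda_k+2\tau_k$, so
$|\lambda_{k+1}-\lambda_k|$ is summable. Let $I_k=[2^k,2^{k+1}]$ and
$A_k=2^{-k}\sup_{t\in I_k}(\ell(t)-\lambda_kt)$. This is a bounded nonnegative
sequence. Each $t\in I_k$ is the sum of an element of $I_{k-1}$ and one of the
numbers $2^{k-1}$, $2^k$. Hence for $k\ge1$
\[
A_k\le\tfrac12A_{k-1}+2|\lambda_k-\lambda_{k-1}|+4\tau_k,
\]
and $A_k$ is summable. For $t\in I_k$, apply \eqref{subadd} with
$t'=2^{k+2}-t\in I_{k+1}$ to get
\[
2^{-k}(\lambda_kt-\ell(t))\le2A_{k+1}+4|\lambda_{k+2}-\lambda_k|
+4|\lambda_{k+1}-\lambda_k|+4\tau_k .
\]
Thus $B_k=4^{-k}\sup_{t\in I_k}|\psi(e^{tv})-\lambda_kt^2|$ is summable.
Finally,
\[
4^{-k}\sup_{|t|\le2^k}|\psi(e^{tv})-\lambda_kt^2|\le
4^{1-k}+\sum_{j=0}^{k-1}4^{j-k}\big(B_j+4|\lambda_j-\lambda_k|\big).
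\]
The right side is summable, because
$|\lambda_j-\lambda_k|\le\sum_{j\le i<k}|\lambda_{i+1}-\lambda_i|$.
\end{proof}

Until subsection \ref{sum} we put no growth condition on $\psi$. The following
notation records the errors that we will be able to absorb.

\begin{Def}
Let $A$ and $B$ be real quantities depending on the gauge (in case $(-)$, on the
action) and on parameters in $\R$ or $F$ which range over a fixed bounded set.
We write $A\lle B$ if for every $\eps>0$ there are a constant $K$ and finitely
many $c_j\ge0$ and $r_j>0$, with $\sum c_j\le\eps$, such that
\[
A\le B+\sum_jc_j\frac{W(r_j)}{r_j^2}+K\big(\sigma(K)+\tau(K)\big)
\]
for all gauges of the case at hand and all values of the parameters. We write
$A\approx B$ if $A\lle B$ and $B\lle A$.
\end{Def}

The lemmas below are asserted for every bounded set of parameters. The numbers
$K,c_j,r_j$ may depend on that set, and on auxiliary numbers fixed during a
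proof, but never on the gauge. We use three rules.
\begin{enumerate}
\item[(R1)] Relations $\lle$ may be added, chained, and multiplied by bounded
nonnegative factors. For fixed $r$, $\sigma(r)\approx0$ and $\tau(r)\approx0$.
\item[(R2)] If for each $\eps>0$ there is $r>0$ with $A\lle B+\eps W(r)/r^2$,
then $A\lle B$.
\item[(R3)] If $\alpha,\beta,\gamma\ge0$, $\alpha\le\beta+\gamma$,
$\gamma^2\approx0$, and $\min(\alpha,\beta)^2\le W(r)$ for a fixed $r$, then
$\alpha^2\lle\beta^2$.
\end{enumerate}
The first two are immediate. The third follows from them, because
$\alpha^2\le\beta^2+\eps W(r)+(1+\eps^{-1})\gamma^2$ for every $\eps>0$.

\subsection{Flat strips}
Fix $v\in\Dir$, and put $a^t=e^{tv}$ and $\lambda=\psi(a)$. If
$r\ge\max(1,|t|)$, then $|\psi(a^t)-\lambda t^2|\le(1+t^2)\sigma(r)$. So
\begin{equation}\label{line}
\psi(a^t)\approx\lambda t^2 .
\end{equation}
In case $(-)$, \eqref{cat} and \eqref{line} give
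\begin{equation}\label{near}
d\big(a^tp,[a^up,a^{u'}p]_\theta\big)^2\approx0\qquad\text{when }
t=(1-\theta)u+\theta u'.
\end{equation}
For $w\in F_2$ put
\[
H_w(t)=\psi(a^tw)-\lambda t^2,\qquad w_t=a^{-t}wa^t .
\]
Then $H_w(0)=\psi(w)$, and $|H_w(t)|\lle W(r)$ when $|t|,|w|\le r$. The first
estimate uses only \eqref{two}.

\begin{Lem}\label{positive}
For $t\in\R$ and $w\in F_2$, we have $H_w(t)\gge0$.
\end{Lem}

\begin{proof}
Replacing $v$ by $-v$ if necessary, assume $t\ge0$. Fix $\delta>0$ and let
$g=a^tw$. By Lemma \ref{sublinear} there is a power of two $N$, the same for all
values of the parameters, such that $g^N=a^{Nt}w'$ with $w'\in F_2$ and
$|w'|\le r:=\delta N$. Repeated use of \eqref{two} with $\theta=\frac12$ gives
$\psi(g^N)\lle N^2\psi(g)$. Also
$\psi(w'^{-1}a^r)=\psi(a^{-r}w')\lle\lambda r^2+W(r)$.

Apply \eqref{two} to the product $g^N\cdot w'^{-1}a^r=a^{N(t+\delta)}$ with
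$\theta=\delta/(t+\delta)$, and multiply by $(t+\delta)/(\delta N^2)$. The
result is
\[
\lambda t(t+\delta)\lle\psi(g)+\lambda t\delta+t\delta\,\frac{W(r)}{r^2}.
\]
Since $t$ is bounded and $\delta$ is arbitrary, (R2) applies.
\end{proof}

The next lemma is an approximate form of the flat strip theorem in case $(-)$,
and of the splitting theorem in case $(+)$.

\begin{Lem}\label{pyth}
For $t\in\R$ and $w\in F_2$, we have $\psi(a^tw)\approx\psi(a^t)+\psi(w)$.
\end{Lem}

\begin{proof}
We must show that $H_w(t)\approx\psi(w)$.

\smallskip
\emph{Case $(+)$.} We claim that $H=H_w$ is approximately concave:
\begin{equation}\label{concave}
(1-\theta)H(u)+\theta H(u')\lle H(t)\qquad\text{when }
t=(1-\theta)u+\theta u',\ \ 0\le\theta\le1 .
\end{equation}
Fix $\delta>0$. Apply \eqref{five} to the points
$a^tw,\ a^{-t},\ a^{t-u},\ a^{t-u'}$, with weights proportional to
$\delta,\ \delta,\ 1-\theta,\ \theta$. With these weights the real numbers
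$t,\,-t,\,t-u,\,t-u'$ have mean zero. For real numbers $u_i$ of mean zero we have
$\sum_{i<j}\mu_i\mu_j(u_i-u_j)^2=\sum\mu_iu_i^2$. So by \eqref{line} the
multiples of $\lambda$ cancel, and what remains is
\[
\delta^2H(2t)+\delta\big((1-\theta)H(u)+\theta H(u')\big)
\lle\delta(1+2\delta)H(t).
\]
Dividing by $\delta$ gives \eqref{concave} with an extra error $3\delta W(r)$,
where $r$ does not depend on $\delta$. Rule (R2) removes this error.

Now fix $N\ge1$. By \eqref{concave} and Lemma \ref{positive},
\begin{align*}
H(t)&\gge(1-\tfrac1N)H(0)+\tfrac1NH(Nt)\gge(1-\tfrac1N)H(0),\\
(N+1)H(0)&\gge NH(t)+H(-Nt)\gge NH(t).
\end{align*}
Hence $|H(t)-\psi(w)|\lle\psi(w)/N$, and (R2) finishes this case.

\smallskip
\emph{Case $(-)$.} We first show that $\psi(w_t)\lle\psi(w)$. Fix $\delta>0$.
By Lemma \ref{sublinear}, choose $N\ge1$ with $|w_{Nt}|\le r:=\delta N$. Let
$y=[p,a^{Nt}p]_{1/N}$. By \eqref{conv},
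\[
\|w_t\|=d(a^tp,wa^tp)\le d(y,wy)+2d(a^tp,y)
\le\|w\|+\frac{\|w_{Nt}\|}N+2d(a^tp,y).
\]
By \eqref{near}, $(\|w_t\|-\|w\|)_+^2\lle2\delta^2W(r)/r^2$. Rules (R2) and (R3)
now give $\psi(w_t)\lle\psi(w)$.

Next apply \eqref{quad} to $p,\ a^{-t}p,\ wa^{-t}p,\ wp$. This gives
\begin{equation}\label{upper}
H_w(t)+H_{w^{-1}}(t)\lle\psi(w)+\psi(w_{-t})\lle2\psi(w).
\end{equation}
By Lemma \ref{positive}, $H_w(t)\lle2\psi(w)$.

Finally fix any $N\ge1$ and let $y=[a^{-t}p,a^{Nt}p]_{1/(N+1)}$. Then
$d(p,y)^2\approx0$ by \eqref{near}. So (R3), \eqref{cat} and \eqref{line} give
\[
\psi(w)\lle d(wp,y)^2\lle\frac{NH_w(t)+H_w(-Nt)}{N+1}
\lle\frac{NH_w(t)+2\psi(w)}{N+1}.
\]
Thus $\psi(w)\lle H_w(t)+\psi(w)/N$, and $\psi(w)\lle H_w(t)$ by (R2). The same
holds for $w^{-1}$, and then \eqref{upper} gives $H_w(t)\lle\psi(w)$.
\end{proof}

\begin{Lem}\label{third}
For $u\in F_3$ we have $\psi(u)\approx0$. Consequently, for $v\in\Dir$ and
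$w\in F_2$,
\begin{equation}\label{mod}
\psi(g)\approx\psi(e^{tv})+\psi(w)\qquad\text{whenever }g\equiv e^{tv}w .
\end{equation}
\end{Lem}

\begin{proof}
We have $\psi(a^tw_t)=\psi(wa^t)=\psi(a^{-t}w^{-1})$. Lemma \ref{pyth} therefore
gives $\psi(w_t)\approx\psi(w)$, and so by \eqref{two}
\begin{equation}\label{comm}
\psi(w^{-1}a^{-t}wa^t)\lle4\psi(w).
\end{equation}
The factor $4$ does not depend on the range of $t$, so we may take $w$ small and
$t$ large.

Choose a basis of $V_3\oplus\dots\oplus V_s$ of the form $[z_l,v_{i(l)}]$,
$1\le l\le M$, where $z_l\in V_{j(l)-1}$ and $3\le j(1)\le\dots\le j(M)$. Fix
$0<\delta\le1$ and let
\[
\gamma_l(t)=e^{-\delta z_l}e^{-tv_{i(l)}}e^{\delta z_l}e^{tv_{i(l)}} .
\]
Modulo $F_{j(l)+1}$ this element equals $\exp(\delta t[z_l,v_{i(l)}])$. Solving
successively in $F_3/F_4$, $F_4/F_5,\dots$, we write
$u=\gamma_1(t_1)\cdots\gamma_M(t_M)$. When $u$ ranges over a bounded set, the
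$t_l$ range over a bounded set which depends on $\delta$. We have
$|e^{\delta z_l}|\le r:=C_1\sqrt\delta$. So \eqref{two} and \eqref{comm} give
\[
\psi(u)\lle C_2W(r)=C_2C_1^2\,\delta\,\frac{W(r)}{r^2},
\]
with $C_1,C_2$ independent of $\delta$. By (R2), $\psi(u)\approx0$.

For each $\eps>0$, \eqref{two} now gives $\psi(wu)\lle(1+\eps)\psi(w)$. By (R2)
and symmetry, $\psi(wu)\approx\psi(w)$. Lemma \ref{pyth} then yields
\eqref{mod}.
\end{proof}

\subsection{Commutators of horizontal elements}

\begin{Lem}\label{plus}
In case $(+)$, $\psi(e^{t[v_i,v_j]})\approx0$ for $t\in\R$ and $i<j$.
\end{Lem}

\begin{proof}
Suppose that $x$, $y$, $x+y$ and $x-y$ are all bounded multiples of elements of
$\Dir$. Apply \eqref{five} to $e^{\pm x},e^{\pm y}$ with equal weights. By
\eqref{line} we get
\[
\sum_{\pm,\pm}\psi(e^{\pm x}e^{\pm y})\lle4\psi(e^x)+4\psi(e^y).
\]
By \eqref{mod}, this says that
\[
\psi(e^{x+y})+\psi(e^{x-y})+2\psi(e^{[x,y]/2})\lle2\psi(e^x)+2\psi(e^y).
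\]
The same inequality for the pair $x+y,\ x-y$, together with \eqref{line}, gives
\[
2\psi(e^x)+2\psi(e^y)\lle\psi(e^{x+y})+\psi(e^{x-y}).
\]
Hence $\psi(e^{[x,y]/2})\approx0$. Take $x=\sqrt{2|t|}\,v_i$ and
$y=\sqrt{2|t|}\,v_j$.
\end{proof}

\begin{Lem}\label{minus}
In case $(-)$, $\psi(e^{t[v_i,v_j]})\approx0$ for $t\in\R$ and $i<j$.
\end{Lem}

\begin{proof}
In this proof put $a=e^{tv_i}$, $b=e^{v_j}$, $z=e^{t[v_i,v_j]}$,
$\Lambda=\psi(a)$ and $\varphi(k)=\psi(z^k)$. Fix an odd integer $n\ge3$, and
let
\[
L=n^2,\qquad E=\frac1{n^4}\max_{|k|\le n^3}\varphi(k).
\]
For $|k|\le n^3$ we have $|z^k|\le r:=C_0n^{3/2}$, with $C_0$ independent of
$n$. Thus $E\le C_0^2n^{-1}W(r)/r^2$. By (R2), it is enough to prove that
$\varphi(1)\lle CE$ with an absolute constant $C$.

Let $g=b^{-1}ab\equiv az$ and $\tilde g=b^{-L}ab^L\equiv az^L$. For each integer
$k$, \eqref{mod} and \eqref{line} give
\begin{equation}\label{powers}
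\psi(g^k)\approx k^2\Lambda+\varphi(k),\qquad
\psi(a^{-k}g^k)\approx\varphi(k).
\end{equation}
The same holds for $\tilde g$, with $\varphi(kL)$ in place of $\varphi(k)$.

\smallskip
\emph{Step 1: a point which $\tilde g$ moves efficiently.} Let $q$ be the
barycenter of the $n$ points $\tilde g^kp$, $|k|<n/2$. Let $q_0$ be the
barycenter of the points $a^kp$, $|k|<n/2$. After reordering, the lists which
define $q$ and $\tilde gq$ differ in only one entry. So \eqref{bar} gives
\[
d(q,\tilde gq)^2\le\frac{\psi(\tilde g^n)}{n^2}\lle\Lambda+LE,\qquad
d(q,q_0)^2\le\frac1n\sum_k\psi(a^{-k}\tilde g^k)\lle L^2E .
\]
Since $d(q_0,a^kp)^2+d(q_0,a^{-k}p)^2\ge\frac12\psi(a^{2k})$, the second part of
\eqref{bar} gives
\[
d(p,q_0)^2\le\frac1n\sum_k\Big(\psi(a^k)-\frac14\psi(a^{2k})\Big)\approx0 .
\]
Therefore $d(p,q)^2\lle2L^2E$.

\smallskip
\emph{Step 2: a point near $p$ which $g$ moves efficiently.} Let
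$y=[p,b^Lq]_{1/L}$, $p'=b^{-1}y$ and $\delta=d(p,p')$. By \eqref{conv},
\begin{equation}\label{eff}
d(p',gp')^2=d(y,ay)^2\le\Big(1-\frac1L\Big)\Lambda+\frac1Ld(q,\tilde gq)^2
\lle\Lambda+E .
\end{equation}
Again by \eqref{conv}, $\delta=d(bp,y)\le d(bp,[p,b^Lp]_{1/L})+d(p,q)/L$. So
$\delta^2\lle4E$, by \eqref{near}.

\smallskip
\emph{Step 3: lower bounds for displacement at $p'$.} For $\gamma\in F$, apply
\eqref{quad} to $p,\ \gamma p,\ \gamma p',\ p'$. The squared diagonals add up to
$d(\gamma^{-1}p,p')^2+d(\gamma p,p')^2\ge\frac12\psi(\gamma^2)$. Hence
$d(p',\gamma p')^2\ge\frac12\psi(\gamma^2)-\psi(\gamma)-2\delta^2$. With
\eqref{powers} this gives
\[
d(p',g^kp')^2\gge k^2\Lambda+\tfrac12\varphi(2k)-\varphi(k)-8E .
\]
Taking $k=1$ and comparing with \eqref{eff}, we obtain
\begin{equation}\label{slow}
\varphi(2)\lle2\varphi(1)+18E .
\end{equation}
Taking $k=2L\le n^3$, we obtain
\begin{equation}\label{axis}
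d(p',g^2p')^2\ge L^{-2}d(p',g^{2L}p')^2\gge4\Lambda-2E .
\end{equation}

\smallskip
\emph{Step 4: convexity.} Let $x=[p,a^2p]_{1/2}$ and $x'=[p',g^2p']_{1/2}$. By
\eqref{near}, $d(ap,x)^2\approx0$. By \eqref{cat}, \eqref{eff} and \eqref{axis},
\[
d(gp',x')^2\le d(p',gp')^2-\tfrac14d(p',g^2p')^2\lle2E .
\]
By \eqref{conv}, $d(x,x')\le\delta+\frac12d(a^2p,g^2p)$. Therefore
\[
\|a^{-1}g\|\le\tfrac12\|a^{-2}g^2\|+\xi,\qquad
\xi=2\delta+d(ap,x)+d(gp',x'),
\]
and $\xi^2\lle54E$. We square this, using
$(\alpha+\beta)^2\le\frac32\alpha^2+3\beta^2$, and apply \eqref{powers} and
\eqref{slow}:
\[
\varphi(1)\lle\tfrac38\varphi(2)+162E\lle\tfrac34\varphi(1)+169E .
\]
So $\varphi(1)\lle676E$, as required.
\end{proof}

\subsection{Summation over scales}\label{sum}

\begin{proof}[Proof of Theorem \ref{main}]
Every $w$ in a bounded subset of $F_2$ is a product
$\big(\prod_{i<j}e^{t_{ij}[v_i,v_j]}\big)u$, with $t_{ij}$ and $u\in F_3$
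bounded. By \eqref{two} and Lemmas \ref{third}, \ref{plus} and \ref{minus}, we
have $\psi(w)\approx0$. Lemma \ref{pyth} then shows that $W(1)\lle0$.

Use the definition of $\lle$ with $\eps=\frac18$, and round each $r_j$ up to a
power of two. We obtain $J$, $K$ and $c_j\ge0$ with $\sum c_j\le\frac12$, such
that every gauge of the case at hand satisfies
\[
W(1)\le\sum_{|j|\le J}c_j\frac{W(2^j)}{4^j}+K(\sigma+\tau)(2^J).
\]
The gauge $4^{-k}\psi\circ h_{2^k}$ belongs to the same case as $\psi$. Its
functions $W,\sigma,\tau$ are $4^{-k}W(2^k\,\cdot)$,
$4^{-k}\sigma(2^k\,\cdot)$ and $4^{-k}\tau(2^k\,\cdot)$. So the numbers
$W_k=4^{-k}W(2^k)$ satisfy
\[
W_k\le\sum_{|j|\le J}c_jW_{k+j}+K4^{-k}(\sigma+\tau)(2^{k+J}).
\]
Sum this over $J\le k\le n-J$, and use $W_k\le9$ for the remaining
$k\in[0,n]$. By Lemma \ref{straight},
\[
\sum_{k=0}^nW_k\le\frac12\sum_{k=0}^nW_k+CT .\qedhere
\]
\end{proof}

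\section{From maps to gauges}\label{avg}

In this section $C$ denotes constants which depend only on $(G,d)$.

\begin{proof}[Proof of Theorem \ref{E}]
Let $\chi:G\to[0,1]$ be the function $\min(1,(3-|x|/R)_+)$. It is
$1/R$-Lipschitz, equals $1$ on $B(2R)$, and vanishes off $B(3R)$. Normalize Haar
measure so that $\vol B(R)=1$. Then $\vol B(3R)\le C$. For each kind of target we
construct a symmetric function $\Psi$ on $G$ such that
\begin{equation}\label{Psi}
\Psi(g)\le C(1+|g|)^2,\qquad
\Psi(g)\ge\int_{B(R)}d_X(f(x),f(xg))^2dx\quad\text{if }|g|\le R.
\end{equation}

Suppose first that $X$ is $CAT_0$. Let $o=f(e)$. Put
$\tilde f(x)=[o,f(x)]_{\chi(x)}$ on $B(3R)$ and $\tilde f=o$ elsewhere. Since
$d_X(o,f(x))\le4R$, \eqref{conv} gives
$d_X(\tilde f(x),\tilde f(y))\le1+5d(x,y)$. The group $G$ acts isometrically, by
right translation of the variable, on the $CAT_0$ space of maps $G\to X$ at
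finite $L^2$ distance from $o$. The squared displacement of $\tilde f$ is
\[
\Psi(g)=\int_Gd_X(\tilde f(x),\tilde f(xg))^2dx .
\]
The integrand vanishes off $B(3R)\cup B(3R)g^{-1}$, so \eqref{Psi} holds.

Suppose next that $X$ is $CBB_\kappa$ with $\kappa\ge-R^{-2}$. Put
\[
\Psi(g)=\int_G\chi(x)\chi(xg)\,d_X(f(x),f(xg))^2dx .
\]
This function is symmetric and satisfies \eqref{Psi}. We claim that for $r\ge1$
it satisfies \eqref{five} with an error of at most $Cr^3/R$. For $r\ge R$ this
follows from \eqref{Psi}. So let $1\le r\le R$, $g_0=e$ and
$|g_1|,\dots,|g_4|\le r$. For $0\le i,j\le4$,
\[
\Psi(g_i^{-1}g_j)=\int_G\chi(xg_i)\chi(xg_j)\,d_X(f(xg_i),f(xg_j))^2dx .
\]
Replace the weight $\chi(xg_i)\chi(xg_j)$ by the common weight
$\min_{0\le l\le4}\chi(xg_l)^2$. The weight changes by at most $4r/R$, on a set
of volume at most $C$. So each integral changes by at most $Cr^3/R$. Now apply
Lemma \ref{LSS} under the integral sign, with base point $f(x)$, $k=1/R$ and
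radius $2r$. This contributes an error of at most $Cr^4/R^2$, and the claim
follows.

Take $F$ and $P$ from Lemma \ref{lift}, and let $\psi=C^{-1}\Psi\circ P$, with
$C$ so large that $\psi(g)\le(1+|g|)^2$. For the first kind of target we are in
case $(-)$. For the second we are in case $(+)$, with $\tau(r)\le Cr^3/R$ for
$r\ge1$. In both cases Theorem \ref{main} shows that
$\sum_{1\le2^k\le CR}4^{-k}W(2^k)$ is bounded independently of $R$, $X$ and $f$.
By Lemma \ref{lift}, $\Psi(w)\le CW(C2^k)$ for $w\in[G,G]$ with $|w|\le2^k$ and
$k\ge0$. Together with \eqref{Psi}, this proves the theorem.
\end{proof}

\section{Applications of Theorem \ref{E}}\label{app}

\subsection{Lower bounds}
For a map $f$, let $\omega_f(t)$ be the infimum of $d_X(f(x),f(y))$ over pairs
with $d(x,y)\ge t$.

\begin{Def}
An unbounded pointed geodesic space $Y$ \emph{collapses} in $\X$ if there are
$0<c\le1$ and $C$ with the following property. For all $R\ge1$, every map $f$ of
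the ball $B(R)\subset Y$ into a member of $\X$ with
$d_X(f(x),f(y))\le1+d(x,y)$ satisfies
\begin{equation}\label{collapse}
\sum_{1\le2^k\le cR}4^{-k}\omega_f(2^k)^2\le C .
\end{equation}
\end{Def}

Each term of the sum is at most $4$, and $\X$ is closed under rescaling. It
follows that if $Y$ collapses and embeds quasi-isometrically into $Y'$, then
$Y'$ collapses.

\begin{Lem}\label{lower}
If $G$ collapses in $\X$, then every admissible function satisfies \eqref{dini},
and $D_\X(G,R)\ge C^{-1}\sqrt{\log R}$ for $R\ge2$.
\end{Lem}

\begin{proof}
For the first claim, rescale the target by $1/L$ and let $R\to\infty$ in
\eqref{collapse}. This gives $\sum4^{-k}\rho(2^k)^2<\infty$, which is equivalent
to \eqref{dini}. For the second claim we may assume that $R$ is large and
$D\le\sqrt R$. We have $\omega_f(t)\ge t/2D$ for $t\ge2D$. So at least a constant
times $\log R$ of the terms in \eqref{collapse} are at least $1/4D^2$.
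\end{proof}

\begin{Lem}\label{hom}
Let $G$ be a connected Lie group and $H$ a simply connected nilpotent Lie group,
both with left invariant Riemannian metrics. Let $\iota:H\to G$ be a continuous
homomorphism. Suppose there are $c>0$ and, for all large $k$, elements
$w_k\in[H,H]$ with $|w_k|\le2^k$ and $|\iota w_k|\ge c2^k$. Then $G$ collapses in
both classes.
\end{Lem}

\begin{proof}
Let $f$ be defined on $B(R)\subset G$. Let $\nu$ be a Borel map of $B(R)$ onto a
finite subset which moves points by at most $1$. Since $\iota$ is Lipschitz,
Theorem \ref{E} applies to $f\circ\nu\circ\iota$ on a ball of radius
proportional to $R$, once the target is rescaled by a fixed factor. For $w=w_k$
and $k$ large, the integrand is at least a constant times $\omega_f(c2^k-2)^2$.
Shifting $k$ by a bounded amount gives \eqref{collapse}.
\end{proof}

\subsection{Upper bounds}
We recall the constructions of \cite{As,Te}. Suppose that $G$ admits maps
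$\Phi_k$, $k\ge0$, into Hilbert space, with $\Phi_k(e)=0$ and
\begin{equation}\label{blocks}
\begin{aligned}
\|\Phi_k(x)-\Phi_k(y)\|&\le C2^{-k}(1+d(x,y)),\\
\|\Phi_k(x)-\Phi_k(y)\|&\ge1\quad\text{if }d(x,y)\ge2^k .
\end{aligned}
\end{equation}
If $\rho$ satisfies \eqref{dini}, then the map
$\bigoplus_{k\ge0}\rho(2^{k+1})\Phi_k$ shows that $\rho$ is admissible. A
multiple of the map $\bigoplus_{1\le2^k\le2R}2^k\Phi_k$ shows that
$D_\X(G,R)\le C\sqrt{\log R}$.

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The subgroup $[G,G]$ is connected and unbounded, so it has elements of every
length. Lemma \ref{hom} with $H=G$, and Lemma \ref{lower}, give the lower bounds.

Let $\phi_k$ be the function $(2^{k-1}-|\cdot|)_+$, normalized in $L^2(G)$. Put
$\Phi_k(x)=\phi_k(x^{-1}\,\cdot)-\phi_k$. Volume doubling gives
$\|\Phi_k(x)-\Phi_k(y)\|\le C2^{-k}d(x,y)$. If $d(x,y)\ge2^k$, the two
translates of $\phi_k$ are orthogonal. So \eqref{blocks} holds.

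For the biLipschitz statement it remains to check that $\Phi_0$ contracts
distances below $1$ by at most a constant factor. Let $g=x^{-1}y=e^u$ with
$0<|g|\le1$. The length of $u$ is at least $|g|$, and the exponential map is
proper. Hence $|g^n|\ge1$ for some $n\le C/|g|$, and
$1\le\|\Phi_0(g^n)\|\le n\|\Phi_0(x)-\Phi_0(y)\|$.
\end{proof}

\subsection{The local theorem}

\begin{proof}[Proof of Theorem \ref{C}]
After a translation, $B(3r)\subset U$ for some $0<r\le1$. Suppose that $X$ is
$CBA_\kappa$. Shrinking $r$ and rescaling $X$, we may assume that $f(B(3r))$ is
a set of diameter at most $\pi$ in a $CAT_1$ space. By Berestovskii's theorem
\cite[II.3.14]{BH}, the Euclidean cone over that space is $CAT_0$. Two points of
our set at distance $\delta$ lie at distance $2\sin(\delta/2)$ when placed at
height one in the cone. So we may assume that $X$ is $CAT_0$ or $CBB_\kappa$.
Rescaling $X$ and shrinking $r$ again, we may also assume that $f$ is
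$1$-Lipschitz and that $\kappa\ge-r^{-2}$. These changes multiply $\rho$ by a
positive constant.

For large $n$, apply Theorem \ref{E} to $f\circ h_{2^{-n}}$, with $R=2^nr$ and
with the metric of $X$ multiplied by $2^n$. We get
\[
\sum_{2^{-n}\le2^j\le r}4^{-j}\rho(2^j)^2\le C .
\]
Letting $n\to\infty$ shows that the integral is finite.

In a Carnot group, the maps $\Phi_k$ of the last proof have the stated Lipschitz
and separation properties for all integers $k$. If the integral is finite, then
$\rho(1)\Phi_0\oplus\bigoplus_{k<0}\rho(2^{k+1})\Phi_k$ is the required map.
\end{proof}

\subsection{Connected Lie groups}
A Lie group is \emph{triangulable} if it is isomorphic to a closed connected
group of real upper triangular matrices. We use the following results.
\begin{enumerate}
\item[(a)] Every connected Lie group is quasi-isometric to a triangulable group
\cite[Lemma 3.A.1]{CT2}.
\item[(b)] The largest quotient $N$ of polynomial growth of a triangulable group
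$G$ is simply connected and nilpotent. If $N$ is abelian, then $G$ embeds
quasi-isometrically into a $CAT_0$ space \cite{Co}.
\item[(c)] A connected Lie group which is not of polynomial growth contains a
quasi-isometrically embedded infinite rooted binary tree \cite{CT1}.
\item[(d)] If $G$ is an amenable connected Lie group, then for each $r\ge1$
there is a unit vector $\phi\in L^2(G)$, supported in $B(r)$, with
$\|\phi(g^{-1}\,\cdot)-\phi\|\le C/r$ for $|g|\le1$. Here $C$ does not depend on
$r$ \cite{Te}.
\end{enumerate}
The last lemma is not new. It expresses the Markov $2$-convexity of
nonnegatively curved spaces (see \cite{EMN} and the references there), and we
include the short proof.

\begin{Lem}\label{tree}
The rooted binary tree collapses in the class of $CBB_0$ spaces.
\end{Lem}

\begin{proof}
Let $2^n\le R$, and let $x_0,\dots,x_{2^n}$ be a uniformly random path
descending from the root. Let $4^kE_k$ be the mean of
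$d_X(f(x_{j2^k}),f(x_{(j+1)2^k}))^2$ over the path and over $0\le j<2^{n-k}$.
Then $E_0\le4$. For $k<n$ and $j$ even, put $x=x_{j2^k}$, $y=x_{(j+1)2^k}$ and
$z=x_{(j+2)2^k}$. Let $z'$ be obtained from $z$ by switching the first step
after $y$. Then $d(z,z')=2^{k+1}$, and $(x,y,z')$ has the same law as $(x,y,z)$.
Apply Lemma \ref{LSS} with base point $f(y)$ to $f(x),f(z),f(z')$, with weights
$\frac12,\frac14,\frac14$. Averaging gives
\[
4^kE_{k+1}+\tfrac1{16}\omega_f(2^{k+1})^2\le4^kE_k .
\]
Divide by $4^k$ and sum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The two alternatives exclude each other, because (1) makes $D_\X(G,R)$ bounded.
Triangulable groups are amenable, so by (d) they admit maps $\Phi_k$ satisfying
\eqref{blocks} for large $k$. Such maps can be transported by a quasi-isometry,
with a shift in $k$. For the finitely many remaining $k$, we use the translates
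of any unit vector of $L^2(G)$ supported in $B(1/3)$. By (a), the upper bounds in
(2) therefore hold for every $G$.

By Lemma \ref{lower}, it remains to show that $G$ either satisfies (1) or
collapses in $\X$. By (a) we may assume that $G$ is triangulable.

Consider the class of $CBB_0$ spaces. If $G$ is not of polynomial growth, it
collapses by (c) and Lemma \ref{tree}. Otherwise $G$ is simply connected and
nilpotent, by (b). It is then either $\R^n$, or it collapses by Lemma \ref{hom}.
This also proves the last sentence of the theorem.

Consider the class of $CAT_0$ spaces. By (b) we may assume that $N$ has step
$s\ge2$. A Cartan subalgebra $\mathfrak h$ of the Lie algebra of $G$ is
nilpotent, and it maps onto the Lie algebra $\mathfrak n$ of $N$, since
$\mathfrak n$ is nilpotent. Let $H$ be the simply connected group with Lie
algebra $\mathfrak h$, and let $\iota:H\to G$ be the natural homomorphism.
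Choose $\zeta$ in the $s$th term of the lower central series of $\mathfrak h$
with nonzero image in $\mathfrak n$. The projection $G\to N$ is Lipschitz. So the
estimates recalled in section \ref{nil} give, for $t\ge1$,
\[
|e^{t\zeta}|\le Ct^{1/s},\qquad|\iota(e^{t\zeta})|\ge C^{-1}t^{1/s}.
\]
By Lemma \ref{hom}, $G$ collapses.
\end{proof}

\end{document}
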